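\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\mand{\qquad\mbox{and}\qquad}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Unimodular points and Shapiro's conjecture]{Unimodular points on curves and Shapiro's conjecture on exponential polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H.~S.~Shapiro (1958) conjectured that two coprime exponential polynomials have finitely many common zeros. We prove this when the frequencies lie in a number field $K$ with $K\cap\R=\Q$, with a bound independent of the coefficients. For exponential sums with algebraic coefficients we prove it whenever $[K\cap \R:\Q]\le 2$ or $[K:\Q]=3$. For exponential sums generated by three arbitrary real frequencies, we show that a counterexample can only come from a curve with infinitely many unimodular points. The general conjecture remains open.
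\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ailon and Rudnick~\cite{AR}, two multiplicatively independent complex polynomials are simultaneously roots of unity at only finitely many points. Corvaja, Masser and Zannier~\cite{CMZ} proposed to sharpen statements of this kind by replacing the group of torsion points with its closure in the complex topology. Pakovich and Shparlinski~\cite{PS} did so for rational curves. They showed that the level curves $|P_1(z)|=1$ and $|P_2(z)|=1$ of two rational functions meet in boundedly many points, apart from exceptions described by finite Blaschke products.

There is an older problem on common zeros in which the torsion group is replaced with a one-parameter subgroup. An \emph{exponential polynomial} is a function
\begin{equation}\label{eq:f}
f(z)=\sum_{\mu\in\cM}p_\mu(z)e^{\mu z},\qquad p_\mu\in\C[z],
\end{equation}
where $\cM\subseteq\C$ is a finite set of \emph{frequencies}. It is an \emph{exponential sum} if all the $p_\mu$ are constant. Shapiro~\cite{Sha} conjectured that two exponential polynomials with infinitely many common zeros are both multiples of a third one which has infinitely many zeros.

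Van der Poorten and Tijdeman~\cite{vdPT} proved the conjecture for exponential sums when the frequencies of one of them are commensurable, using the Skolem--Mahler--Lech theorem. The general statement is known to follow from Schanuel's conjecture, by work of Shkop~\cite{Shk}, D'Aquino, Macintyre and Terzo~\cite{DMT}, and D'Aquino and Eterovi\'c~\cite{DE}. Unconditional estimates for the set of common zeros, which stop short of finiteness, are given in~\cite{Str}, and real-rooted sums are studied in~\cite{WY}.

Here we prove finiteness unconditionally for explicit groups of frequencies of arbitrarily large rank. As in~\cite{CMZ,PS}, we begin by keeping only the absolute values of the functions involved. What then matters is not the rank of the group of frequencies, but the largest rank of a subgroup lying on one real line. When this is one, the conjecture holds uniformly. When it is two, the conjecture holds for sums with algebraic data. For three real frequencies we arrive at an intersection of two level curves, and the only obstruction is of the kind found in~\cite{PS}. We remove this obstruction for cubic fields, but not in general; see Remark~\ref{rem:open}.

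The tools are classical. The confinement of zeros to strips goes back to P\'olya and Schwengeler. Elimination and Newton polyhedra have been applied to systems of exponential equations by Berenstein and Yger~\cite{BY} and by Kazarnovskii~\cite{Ka}, among others. The Diophantine input consists of theorems of Baker, Gelfond and Schmidt.

\section{Results}

Let $\Lambda\subseteq \C$ be a finitely generated additive group containing the frequencies of $f$ and $g$, and let $\lambda_1,\ldots,\lambda_n$ be a basis of $\Lambda$. Then
\begin{equation}\label{eq:FG}
f(z)=F\left(z,e^{\lambda_1z},\ldots,e^{\lambda_nz}\right),\qquad
g(z)=G\left(z,e^{\lambda_1z},\ldots,e^{\lambda_nz}\right)
\end{equation}
for unique $F,G\in\C[z,y_1^{\pm1},\ldots,y_n^{\pm1}]$. We call $f$ and $g$ \emph{coprime} if $F$ and $G$ are. This means that the set $F=G=0$ has codimension at least two in $\C\times(\C^*)^n$, so it does not depend on the choice of $\Lambda$. After dividing by $\gcd(F,G)$, Shapiro's conjecture for frequencies in $\Lambda$ follows once coprime pairs are known to have finitely many common zeros.

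We first state what we obtain for algebraic frequencies.

\begin{theorem}\label{thm:K}
Let $K\subseteq\C$ be a number field, and let $f$ and $g$ be coprime exponential polynomials with frequencies in $K$.
\begin{enumerate}
\item[(i)] If $K\cap\R=\Q$, then the number of common zeros of $f$ and $g$ is bounded in terms of their frequencies and the degrees of their coefficients.
\item[(ii)] If $[K\cap\R:\Q]=2$ and $f$, $g$ are exponential sums with algebraic coefficients, then they have finitely many common zeros.
\item[(iii)] If $[K:\Q]=3$ and $f$, $g$ are exponential sums with algebraic coefficients, then they have no common zero $z\ne0$.
\end{enumerate}
\end{theorem}

Part~(i) covers every non-real field with no intermediate subfield, in particular every non-real field of prime degree. For sums with algebraic coefficients, the three parts together cover all fields of degree at most three and all non-real fields of degree at most five.

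Parts~(i) and~(ii) are special cases of results on arbitrary complex frequencies. Define the \emph{collinear rank} of $\Lambda$ by
$$
\rho(\Lambda)=\max_{w\in\C^*}\,\rank\,(\Lambda\cap\R w).
$$

\begin{theorem}\label{thm:one}
Let $\cM\subseteq\C$ be a finite set generating a group $\Lambda$ with $\rho(\Lambda)\le1$, and let $d\ge0$. There is a constant $C(\cM,d)$ such that any two coprime exponential polynomials of the form~\eqref{eq:f}, with $\deg p_\mu\le d$, have at most $C(\cM,d)$ common zeros.
\end{theorem}

We write $\log^*R$ for the number of times the logarithm must be applied to $R$ to reach a number at most $1$.

\begin{theorem}\label{thm:two}
Suppose that $\rho(\Lambda)\le2$ and that every real quotient of two non-zero elements of $\Lambda$ is algebraic. Let $f$ and $g$ be coprime exponential sums with frequencies in $\Lambda$. If their coefficients are algebraic, then they have finitely many common zeros. For arbitrary complex coefficients, they have $O(\log^*R)$ common zeros with $|z|\le R$, as $R\to\infty$.
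\end{theorem}

If $\Lambda\subseteq K$ and $0\ne\mu\in\Lambda$, then $\Lambda\cap\R\mu\subseteq\mu(K\cap\R)$. Hence $\rho(\Lambda)\le[K\cap\R:\Q]$, and Theorems~\ref{thm:one} and~\ref{thm:two} give parts~(i) and~(ii) of Theorem~\ref{thm:K}.

Now let $\lambda_1,\lambda_2,\lambda_3$ be real numbers, linearly independent over $\Q$. Let $f$ and $g$ be coprime exponential sums given by~\eqref{eq:FG} with $F,G\in\C[y_1,y_2,y_3]$. The set
$$
\cV=\{y\in(\C^*)^3~:~F(y)=G(y)=0\}
$$
is a finite union of irreducible curves. We call such a curve \emph{degenerate} if a non-trivial monomial $y_1^{m_1}y_2^{m_2}y_3^{m_3}$, with $m_j\in\Z$, is constant on it. We call $x\in\R$ \emph{exceptional} if a non-degenerate component of $\cV$ has infinitely many points on the real torus
$$
\T_x=\{y\in(\C^*)^3~:~|y_j|=e^{\lambda_jx},\ j=1,2,3\}.
$$
After rescaling the coordinates, these are unimodular points.

\begin{theorem}\label{thm:three}
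Suppose that $F$ and $G$ have degree at most $d$. Then there are at most $d^2$ exceptional numbers, and at most $C(d)$ common zeros $z$ of $f$ and $g$ for which $\Re z$ is not exceptional. Here $C(d)$ depends only on $d$. If the coefficients of $F$, $G$ and the quotient $\lambda_2/\lambda_1$ are algebraic, then no $x\ne0$ is exceptional.
\end{theorem}

\section{Proofs}

We start with two observations which are used repeatedly.

\begin{lemma}\label{lem:elim}
Let $F,G\in\C[z,y_1^{\pm1},\ldots,y_n^{\pm1}]$ be non-zero and coprime, and let $t$ be one of the variables. The ideal $(F,G)$ contains a non-zero polynomial which does not involve $t$, and whose degree is bounded in terms of the exponents occurring in $F$ and $G$. If $F$ and $G$ do not involve $z$, or have algebraic coefficients, then the same is true of this polynomial.
\end{lemma}

\begin{proof}
After multiplying by monomials in the $y_j$, we may assume that $F$ and $G$ are polynomials divisible by no $y_j$. They are then coprime in the polynomial ring. If one of them does not involve $t$, we take that one. Otherwise we take their resultant with respect to $t$.
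\end{proof}

If one of two coprime exponential polynomials is zero, the other has no zeros. So we always assume that $f$ and $g$ are non-zero.

The second observation is that if a sum of at most $m$ non-zero complex numbers vanishes, then the two largest absolute values differ by a factor of at most $m$. Thus every zero of an exponential sum $\sum c_\mu e^{\mu z}$, with at most $m$ terms and all $c_\mu\ne 0$, lies in one of the strips
\begin{equation}\label{eq:strip}
\bigl|\Re\left((\mu-\mu')z\right)+\log|c_\mu/c_{\mu'}|\bigr|\le\log m,\qquad \mu\ne\mu'.
\end{equation}
The width and direction of such a strip do not depend on the coefficients.

We also need the following bound of Tijdeman~\cite{Ti}. A non-zero function~\eqref{eq:f} with $\deg p_\mu\le d$ has at most
\begin{equation}\label{eq:Tij}
3(d+1)\#\cM+4r\max_{\mu\in\cM}|\mu|
\end{equation}
zeros in any disc of radius $r$.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
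In this proof ``bounded'' means bounded in terms of $\cM$ and $d$. By~\eqref{eq:Tij}, it is enough to cover the common zeros by boundedly many sets of bounded diameter.

Apply Lemma~\ref{lem:elim} with $t=z$. We get a non-zero exponential sum which vanishes at all common zeros, and whose frequencies lie in a finite subset of $\Lambda$ depending only on $\cM$ and $d$. So the common zeros lie in boundedly many strips~\eqref{eq:strip}, with $\mu-\mu'$ in a fixed finite set. Let $\cS$ be one of these strips. Choose $\xi\in\C$ with $|\xi|=1$ and $\Re((\mu-\mu')\xi)=0$. In the real coordinates $s$, $u$ defined by $z=\xi(s+iu)$, the strip is given by $u\in I$, where $I$ is an interval of bounded length $w$.

Choose the basis of $\Lambda$, depending only on $\mu-\mu'$, so that $\mu-\mu'\in\Z\lambda_1$, and apply Lemma~\ref{lem:elim} with $t=y_1$. The common zeros are then zeros of a non-zero function
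$$
\sum_{\nu\in\cM_1}q_\nu(z)e^{\nu z},\qquad \cM_1\subseteq\Z\lambda_2+\ldots+\Z\lambda_n,\quad \deg q_\nu\le d_1,
$$
where $\cM_1$ and $d_1$ depend only on $\cM$, $d$ and $\mu-\mu'$. Discard the boundedly many roots of the non-zero $q_\nu$. Every other common zero satisfies
\begin{equation}\label{eq:second}
\bigl|\Re\left((\nu-\nu')z\right)+\log|q_\nu(z)/q_{\nu'}(z)|\bigr|\le\log\#\cM_1
\end{equation}
for some distinct $\nu,\nu'\in\cM_1$ with $q_\nu q_{\nu'}\ne0$. Fix such a pair, and write
$$
\Re\left((\nu-\nu')z\right)=\kappa s+\kappa'u.
$$
The numbers $\nu-\nu'$ and $\lambda_1$ are linearly independent over $\Q$. Since $\rho(\Lambda)\le1$, they are linearly independent over $\R$. Therefore $\kappa\ne0$, and $\kappa$, $\kappa'$ belong to a fixed finite set.

Put $T=1+4d_1/|\kappa|$. Remove from $\cS$ the points whose $s$-coordinate is within $T$ of the $s$-coordinate of a root of $q_\nu q_{\nu'}$. This removes at most $2d_1$ rectangles of bounded diameter, and leaves at most $2d_1+1$ convex pieces. On these pieces the gradient of $\log|q_\nu/q_{\nu'}|$ has length at most $2d_1/T\le|\kappa|/2$. If two points of one piece, with $s$-coordinates $s_1$ and $s_2$, both satisfy~\eqref{eq:second}, then
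$$
|\kappa|\,|s_1-s_2|\le 2\log\#\cM_1+|\kappa'|w+\frac{|\kappa|}{2}\left(|s_1-s_2|+w\right).
$$
Hence $|s_1-s_2|$ is bounded. So the solutions of~\eqref{eq:second} in each piece form a set of bounded diameter, as required.
\end{proof}

For the next proof we recall two results from transcendence theory. The Gelfond--Schneider theorem says that if $\beta$ is an algebraic irrational number and $\ell\ne0$, then $e^\ell$ and $e^{\beta\ell}$ are not both algebraic. Baker's theorem~\cite[Theorem~3.1]{Ba} concerns fixed logarithms $\ell_1,\ldots,\ell_k$ of algebraic numbers. If $\beta_1,\ldots,\beta_k$ are algebraic numbers of bounded degree and of naive height at most $B\ge2$, then $\sum\beta_j\ell_j$ is either zero or larger than $B^{-C}$ in absolute value, where $C$ does not depend on the $\beta_j$ or on $B$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Here all constants may depend on $f$, $g$ and $\Lambda$, and $c$ denotes a positive constant which may change from line to line. By~\eqref{eq:strip}, the zeros of $f$ lie in finitely many half-strips
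$$
\cS=\{\xi(s+iu)~:~s\ge0,\ |u|\le w\},\qquad |\xi|=1,
$$
for each of which the group
$$
\Lambda_0=\{\mu\in\Lambda~:~\Re(\mu\xi)=0\}
$$
is non-zero. Fix one of them. The group $\Lambda_0$ lies on a real line, so its rank $r$ is $1$ or $2$. Since $\Lambda/\Lambda_0$ is torsion-free, we can choose the basis of $\Lambda$ so that $\lambda_1,\ldots,\lambda_r$ generate $\Lambda_0$.

Let $h$ be a non-zero exponential sum with frequencies in $\Lambda$. Those of its frequencies $\mu$ which maximise $\Re(\mu\xi)$ lie in one coset of $\Lambda_0$. If $\mu_0$ is any one of them, then
\begin{equation}\label{eq:lead}
e^{-\mu_0z}h(z)=h_0(z)+O\left(e^{-c|z|}\right),\qquad z\in\cS,
\end{equation}
where $h_0\ne0$ collects the corresponding terms. The frequencies of $h_0$ lie in $\Lambda_0$ and are differences of frequencies of $h$.

Suppose that $r=1$, and let $h$ be given by Lemma~\ref{lem:elim} with $t=y_1$. Then $h_0$ is a non-zero constant. So the common zeros in $\cS$ are bounded, and hence finite in number.

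Suppose that $r=2$, and let $h$ be given by Lemma~\ref{lem:elim} with $t=y_2$. For a suitable choice of $\mu_0$ we have $h_0(z)=A_1(e^{\lambda_1z})$, where $A_1$ is a polynomial with $A_1(0)\ne0$. Eliminating $y_1$ instead gives a polynomial $A_2$ in the same way. By~\eqref{eq:lead}, the common zeros $z\in\cS$ satisfy
$$
A_j\left(e^{\lambda_jz}\right)=O\left(e^{-c|z|}\right),\qquad j=1,2.
$$
So, once $|z|$ is large, $e^{\lambda_jz}$ is within $O(e^{-c|z|})$ of a root $\alpha_j\ne0$ of $A_j$. There are finitely many pairs $(\alpha_1,\alpha_2)$. We fix one, together with values of $\log\alpha_1$ and $\log\alpha_2$. Then
\begin{equation}\label{eq:ab}
\begin{split}
\lambda_1z&=\log\alpha_1+2\pi ia+O\left(e^{-c|z|}\right),\\
\lambda_2z&=\log\alpha_2+2\pi ib+O\left(e^{-c|z|}\right)
\end{split}
\end{equation}
for some integers $a,b=O(|z|)$. The quotient $\beta=\lambda_2/\lambda_1$ is real and irrational, and so it is algebraic by hypothesis. Eliminating $z$ from~\eqref{eq:ab} gives
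\begin{equation}\label{eq:L}
L=\beta\log\alpha_1-\log\alpha_2+2(\beta a-b)\pi i=O\left(e^{-c|z|}\right).
\end{equation}

Assume first that $f$ and $g$ have algebraic coefficients. Then $\alpha_1$ and $\alpha_2$ are algebraic. For large $|z|$, the number $\ell=\log\alpha_1+2\pi ia$ is non-zero by~\eqref{eq:ab}. If $L=0$, then $e^\ell=\alpha_1$ and $e^{\beta\ell}=\alpha_2$, contrary to the Gelfond--Schneider theorem. So $L\ne0$, and Baker's theorem, with $\pi i=\log(-1)$, gives $|L|>|z|^{-C}$. Together with~\eqref{eq:L}, this bounds $|z|$ and proves the first assertion.

Now allow arbitrary coefficients. By~\eqref{eq:ab} and~\eqref{eq:Tij}, each value of $a$ corresponds to $O(1)$ common zeros. Let $z$ and $z'$ be large common zeros with $|z|\le|z'|$, corresponding to $(a,b)$ and $(a',b')$ with $a\ne a'$. Subtracting the two relations~\eqref{eq:L}, we get
$$
\beta(a-a')-(b-b')=O\left(e^{-c|z|}\right).
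$$
By Liouville's inequality, the left-hand side is at least $|z'|^{-C}$ in absolute value. Therefore $|z'|\ge e^{c|z|}$. It follows that only $O(\log^*R)$ values of $a$ occur for $|z|\le R$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Only part~(iii) remains. We use Gelfond's theorem on algebraic independence in the form of~\cite[Theorem~12.1]{Ba}: if $\xi_1,\xi_2,\xi_3$ are linearly independent over $\Q$, and so are $\eta_1,\eta_2,\eta_3$, then two of the numbers $\xi_j$, $e^{\xi_j\eta_k}$, $1\le j,k\le3$, are algebraically independent.

Enlarge $\Lambda$ so that its basis $\lambda_1,\lambda_2,\lambda_3$ is a basis of $K$ over $\Q$. Suppose that $z\ne0$ is a common zero. The point $y=(e^{\lambda_1z},e^{\lambda_2z},e^{\lambda_3z})$ lies on the curve $F=G=0$, which is defined over $\overline\Q$. So $\Q(y)$ has transcendence degree at most one. Each product $\lambda_j\lambda_k$ is a rational combination of $\lambda_1,\lambda_2,\lambda_3$, and hence each $e^{\lambda_j\lambda_kz}$ is algebraic over $\Q(y)$. Taking $\xi_j=\lambda_j$ and $\eta_k=\lambda_kz$ gives a contradiction.
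\end{proof}

The last proof uses two uniformity results. First, the real field with exponentiation is o-minimal, by Wilkie~\cite{Wi}. Consequently, in a family of sets definable in this structure the number of isolated points is bounded; see~\cite[Chapter~3]{vdD}. Second, by Schmidt~\cite{Sch}, the number of $k\in\Z$ with
\begin{equation}\label{eq:lrs}
c_1\theta_1^k+\ldots+c_N\theta_N^k=0
\end{equation}
is bounded in terms of $N$ alone, provided that the $c_j$ and $\theta_j$ are non-zero complex numbers and no quotient $\theta_j/\theta_l$ with $j\ne l$ is a root of unity.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The map
$$
E(z)=\left(e^{\lambda_1z},e^{\lambda_2z},e^{\lambda_3z}\right)
$$
is injective because $\lambda_2/\lambda_1$ is irrational. Put
$$
U_j(y)=\lambda_1\log|y_j|-\lambda_j\log|y_1|,\qquad j=2,3.
$$
Then $E$ sends the common zeros of $f$ and $g$ into the intersection of level curves
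$$
\cA=\{y\in\cV~:~U_2(y)=U_3(y)=0\}.
$$
These sets form a definable family, with the $\lambda_j$ and the coefficients of $F$ and $G$ as parameters. So the number of common zeros for which $E(z)$ is isolated in $\cA$ is bounded in terms of $d$. Also, $\cV$ has at most $d^2$ components by B\'ezout's theorem.

Next we count the common zeros for which $E(z)$ lies on a given degenerate component. This component is irreducible, so on it we have $y^m=\gamma$ for some primitive $m\in\Z^3$ and some $\gamma\in\C^*$. Write $\langle m,\lambda\rangle=\sum m_j\lambda_j$. If $z_0$ is one of the zeros in question, then all of them have the form
$$
z_k=z_0+\frac{2\pi ik}{\langle m,\lambda\rangle},\qquad k\in\Z.
$$
Since $F$ and $G$ are coprime, one of them, say $F$, is not divisible by $y^m-\gamma$. Group the monomials $y^l$ of $F$ according to the class $[l]\in\Z^3/\Z m$. This gives
$$
f(z_k)=\sum_{[l]}c_{[l]}\theta_{[l]}^k,\qquad
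\theta_{[l]}=\exp\left(2\pi i\frac{\langle l,\lambda\rangle}{\langle m,\lambda\rangle}\right).
$$
The coefficient $c_{[l]}$ vanishes exactly when the corresponding part of $F$ is divisible by $y^m-\gamma$, so not all of them vanish. If $\theta_{[l]}/\theta_{[l']}$ is a root of unity, then $l-l'\in\Q m$ by the independence of the $\lambda_j$, and hence $[l]=[l']$. Thus Schmidt's bound for~\eqref{eq:lrs} applies, and the number of these zeros is bounded in terms of $d$.

Now let $z$ be any remaining common zero. Then $E(z)$ is a non-isolated point of $\cA\cap\cC$ for some non-degenerate component $\cC$. We show that $\Re z$ is exceptional.

On a smooth projective model of $\cC$, the forms $\omega_j=dy_j/y_j$ are linearly independent over $\C$. Indeed, their residues are integers. So a linear relation would give a non-zero $m\in\Z^3$ for which $\sum m_j\omega_j$ has no residues. Then $y^m$ would have no zeros or poles, and would be constant. It follows that the forms
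$$
\vartheta_j=\lambda_1\omega_j-\lambda_j\omega_1,\qquad j=2,3,
$$
are linearly independent, and $\varphi=\vartheta_3/\vartheta_2$ is a non-constant rational function on $\cC$. Note that $dU_j=\Re\vartheta_j$.

On the normalisation of $\cC$, the common zeros of $U_2$ and $U_3$ accumulate at some point above $E(z)$. Since $U_2$ is harmonic and non-constant, we have $U_2=\Re(t^k)$ for some $k\ge1$ and some local coordinate $t$ at this point. The zero set of $U_2$ is therefore a union of $k$ segments through $t=0$. The zeros of the real-analytic function $U_3$ accumulate at $t=0$ on one of these segments, so $U_3$ vanishes on all of it. After rotating $t$, we may assume that $U_2=U_3=0$ for small real $t$.

For a meromorphic germ $\psi$ at $t=0$, put $\psi^*(t)=\overline{\psi(\overline t)}$. For real $t$, both $\vartheta_2/dt$ and $\vartheta_3/dt$ are purely imaginary, and so $\varphi^*=\varphi$. Each $y_j$ is algebraic over $\C(\varphi)$. Applying $*$ to an algebraic relation shows that $y_j^*$ is also algebraic over $\C(\varphi)$. Hence the germs
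$$
w_1=y_1y_1^*\mand w_2=y_2y_2^*
$$
belong to a function field of one variable. For real $t$ we have $w_j=|y_j|^2$, so the vanishing of $U_2$ gives the identity
$$
\lambda_1\frac{dw_2}{w_2}=\lambda_2\frac{dw_1}{w_1}
$$
in this function field. If $w_1$ were non-constant, comparing residues at one of its zeros would make $\lambda_2/\lambda_1$ rational. Therefore $w_1$ is constant, and $|y_1|=e^{\lambda_1\Re z}$ for small real $t$. Since $U_2=U_3=0$ there, the whole segment maps into $\T_{\Re z}$. So $\Re z$ is exceptional.

It remains to describe the exceptional numbers. Let $\cC$ be a non-degenerate component. Its stabiliser in $(\C^*)^3$ is finite, since otherwise $\cC$ would be a coset of a one-dimensional subtorus, and so degenerate. Let $\cC'$ be the irreducible curve obtained from $\cC$ by replacing each coordinate $y_j$ with $1/\overline{y_j}$. Every point of $\cC\cap\T_x$ lies on $E(2x)\cdot\cC'$. If there are infinitely many such points, then
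\begin{equation}\label{eq:refl}
\cC=E(2x)\cdot\cC'.
\end{equation}
If~\eqref{eq:refl} holds for both $x$ and $x'$, then $E(2x-2x')$ stabilises $\cC$ and so has finite order. Its coordinates are positive, and hence $x=x'$. Thus there are at most $d^2$ exceptional numbers.

Finally, suppose that $F$ and $G$ have algebraic coefficients. Then $\cC$ and $\cC'$ are defined over $\overline\Q$. The set of $v\in(\C^*)^3$ with $\cC=v\cdot\cC'$ is finite and defined over $\overline\Q$, so its points are algebraic. By~\eqref{eq:refl}, both $e^{2\lambda_1x}$ and $e^{2\lambda_2x}$ are algebraic. If $\lambda_2/\lambda_1$ is algebraic, the Gelfond--Schneider theorem gives $x=0$.
\end{proof}

\begin{remark}
Suppose that a component $\cC$ of genus zero has infinitely many points on $\T_x$. By~\eqref{eq:refl}, reflection in $\T_x$ induces an antiholomorphic involution of its smooth model, and this involution has fixed points. In a suitable coordinate it is therefore $t\mapsto1/\overline t$. Then $y_j=e^{\lambda_jx}Q_j(t)$, where the rational functions $Q_j$ map the unit circle into itself, and so are quotients of finite Blaschke products. These are the exceptional curves of~\cite{PS}, in three coordinates.
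\end{remark}

\begin{remark}\label{rem:open}
Outside the cubic case, our arguments say nothing about the zeros on an exceptional line. They also do not apply to four or more independent frequencies on one real line. For example, Theorem~\ref{thm:three}, in the variable $iz$, shows that the system
$$
\cos z+\cos\left(\sqrt2\,z\right)=1,\qquad \cos z+\cos\left(\sqrt3\,z\right)=\frac12
$$
has finitely many non-real solutions. We cannot prove that it has finitely many real ones.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AR} N. Ailon and Z. Rudnick, `Torsion points on curves and common divisors of $a^k-1$ and $b^k-1$', \emph{Acta Arith.}, \textbf{113} (2004), 31--38.

\bibitem{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge Univ. Press, 1975.

\bibitem{BY} C. A. Berenstein and A. Yger, `Ideals generated by exponential-polynomials', \emph{Adv. Math.}, \textbf{60} (1986), 1--80.

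\bibitem{CMZ} P. Corvaja, D. Masser and U. Zannier, `Sharpening ``Manin--Mumford'' for certain algebraic groups of dimension 2', \emph{Enseign. Math.}, \textbf{59} (2013), 225--269.

\bibitem{DE} P. D'Aquino and S. Eterovi\'c, `Revisiting the conjectures of Shapiro and Schanuel', preprint, 2026, arXiv:2611.11404.

\bibitem{DMT} P. D'Aquino, A. Macintyre and G. Terzo, `From Schanuel's conjecture to Shapiro's conjecture', \emph{Comment. Math. Helv.}, \textbf{89} (2014), 597--616.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{Ka} B. Ya. Kazarnovskii, `Exponential analytic sets', \emph{Funct. Anal. Appl.}, \textbf{31} (1997), 86--94.

\bibitem{PS} F. Pakovich and I. E. Shparlinski, `Level curves of rational functions and unimodular points on rational curves', \emph{Proc. Amer. Math. Soc.}, \textbf{148} (2020), 1829--1833.

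\bibitem{vdPT} A. J. van der Poorten and R. Tijdeman, `On common zeros of exponential polynomials', \emph{Enseign. Math.}, \textbf{21} (1975), 57--67.

\bibitem{Sch} W. M. Schmidt, `The zero multiplicity of linear recurrence sequences', \emph{Acta Math.}, \textbf{182} (1999), 243--282.

\bibitem{Sha} H. S. Shapiro, `The expansion of mean-periodic functions in series of exponentials', \emph{Comm. Pure Appl. Math.}, \textbf{11} (1958), 1--21.

\bibitem{Shk} A. C. Shkop, `Schanuel's conjecture and algebraic roots of exponential polynomials', arXiv:0910.2989.

\bibitem{Str} `Structure of common zeros of exponential polynomials', preprint, 2026, arXiv:2612.14963.

\bibitem{Ti} R. Tijdeman, `On the number of zeros of general exponential polynomials', \emph{Indag. Math.}, \textbf{33} (1971), 1--7.

\bibitem{WY} Z.-T. Wen and Q.-Y. Yao, `On common zeros of real-rooted exponential sums via Lee--Yang polynomials', preprint, 2026, arXiv:2612.03026.

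\bibitem{Wi} A. J. Wilkie, `Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function', \emph{J. Amer. Math. Soc.}, \textbf{9} (1996), 1051--1094.

\end{thebibliography}

\end{document}
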